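\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Isospectral Euclidean Domains: The Topology Cannot Be Heard.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the spectrum of the Laplacian does not determine the topology of a bounded Euclidean domain. In every dimension $d\geq 3$ we construct two Lipschitz domains which have the same Dirichlet spectrum and the same Neumann spectrum, but are not homotopy equivalent. In every dimension $d\geq 6$ we construct two isospectral polyhedra, one of which is homeomorphic to a ball while the other is not.
\end{abstract}

\section{Introduction}

We study the topological part of the inverse spectral problem for the equation
\begin{equation}
-\Delta u=\lambda u\ \text{ in }\Omega\subset\mathbb{R}^{d},\qquad u=0\ \text{ or }\ \frac{\partial u}{\partial n}=0\ \text{ on }\partial\Omega . \label{eq}
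\end{equation}
Some regularity of $\Omega$ must be assumed, since deleting a point from $\Omega$ changes its topology and does not change its spectrum. By a \textit{domain} we mean a bounded connected open set whose closure, near each boundary point, is bi-Lipschitz equivalent to a closed half-space, with $\partial\Omega$ corresponding to the boundary hyperplane. Lipschitz domains have this property. So do \textit{polyhedra}, i.e. the interiors of compact connected $d$-dimensional piecewise linear (PL) submanifolds of $\mathbb{R}^{d}$. In any domain both problems (\ref{eq}) have discrete spectra, functions from $H^{1}$ have traces on the boundary, and $H_{0}^{1}$ consists of the functions with zero trace. Two domains will be called \textit{isospectral} if their Dirichlet eigenvalues coincide and their Neumann eigenvalues coincide, multiplicities included.

Isospectral domains need not be congruent. On the other hand, the spectrum of a smooth planar domain gives the number of its holes, and therefore its topological type. The spectrum also tells, in any dimension, whether a domain is a round ball. This leaves two questions. Must isospectral domains in $\mathbb{R}^{d}$ be homeomorphic? Can one at least hear whether a domain is a topological ball? We answer both in the negative, the first for all $d\geq 3$ (Theorem \ref{t1}) and the second for all $d\geq 6$ (Theorem \ref{t2}).

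The three-dimensional example is easy to picture. Each of the two solids is a polygonal slab with three tunnels and two ring-shaped cavities. In the first solid the rings surround two different tunnels. In the second one both rings surround the same tunnel.

All our domains consist of seven mirror copies of one tile, arranged along one of two trees. Problem (\ref{eq}) then becomes a problem for a vector function on the tile, with linear gluing conditions on three faces. A constant orthogonal matrix transforms the conditions for one tree into the conditions for the other. The fundamental group and the cup product depend on the gluing in a nonlinear way, and they can distinguish the two trees. For the second question we use contractible tiles, and we encode one of the trees in the fundamental group of the boundary of the tile. The group survives when the copies are glued along this tree. It collapses when they are glued along the other one.

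Earlier work is discussed in section 2, and the gluing is recalled in section 3. The first question is answered in section 4. The contractible tile is built in section 5 and applied to the second question in section 6. The last section describes the limits of the construction and the cases that we leave open.

\section{Historical remarks.}

Kac \cite{Ka} asked whether one can hear the shape of a drum, and in the same paper he discussed whether one can hear its connectivity. For smooth planar domains the number of holes is given by the constant term of the heat trace, see McKean and Singer \cite{MS}. The spectral characterization of the round ball follows from the Weyl law and the Faber--Krahn inequality. Surveys of the subject can be found in \cite{GT}, \cite{MR}.

The topology of a Riemannian manifold has long been known to be inaudible. The first examples are due to Vign\'{e}ras \cite{V} and Ikeda \cite{I}, and simply connected ones were found by An, Yu and Yu \cite{AYY}. Herbrich \cite{H} obtained flat manifolds with boundary which are Dirichlet isospectral and have different numbers of components. None of these examples is a pair of subsets of $\mathbb{R}^{d}$.

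Non-congruent isospectral Euclidean domains were constructed by Urakawa \cite{U} for $d\geq 4$ and by Gordon, Webb and Wolpert \cite{GWW} for $d=2$. The planar examples rest on the theorem of Sunada \cite{Su} and on the transplantation of eigenfunctions, which is due to Buser \cite{Bu} and B\'{e}rard \cite{Be}. Further planar families were given by Buser, Conway, Doyle and Semmler \cite{BCDS}, convex examples in higher dimensions by Gordon and Webb \cite{GW}, and three-dimensional solids by Liu, Sun and Cao \cite{LSC}. The members of these pairs differ in their geometry. We do not know of an earlier pair of isospectral Euclidean domains, in the sense defined above, which are not homeomorphic.

Our gluing pattern is the ``propeller'' pair $7_{1}$ of \cite{BCDS}, and Lemma \ref{l1} below is their transplantation argument written for quadratic forms. What is new here is the choice of the tiles. Contractible manifolds whose boundaries are not simply connected go back to Newman \cite{N}, and Davis \cite{D1} used them as tiles for reflection groups. The handle construction in Lemma \ref{l2} is a relative version of Kervaire's construction of homology spheres with a given fundamental group \cite{Ke}.

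\section{Domains made of seven tiles.}

Let $\triangle$ be an open equilateral triangle with open sides $a,b,c$ of length $10$, and let
\[
\Pi =\triangle\times (-1,1)^{d-2}.
\]
For $s\in\{a,b,c\}$ we denote by $F_{s}=s\times(-1,1)^{d-2}$ the corresponding face of $\Pi$ and by $r_{s}$ the reflection in the hyperplane of $F_{s}$. Consider two triples of involutions of the set $\{0,1,\dots ,6\}$:
\begin{equation}
\begin{array}{lll}
a_{+}=(0\,1)(3\,6), & b_{+}=(0\,2)(1\,4), & c_{+}=(0\,3)(2\,5),\\[2pt]
a_{-}=(0\,1)(2\,5), & b_{-}=(0\,2)(3\,6), & c_{-}=(0\,3)(1\,4).
\end{array} \label{perm}
\end{equation}
We join $j$ and $s_{\pm}j$ by an edge of colour $s$ whenever they are different. This gives two trees $Y_{+}$ and $Y_{-}$. Each of them has the centre $0$ and the arms $(0,1,4)$, $(0,2,5)$, $(0,3,6)$, but the colourings differ.

For each tree we define isometries $g_{j}=g_{j}^{\pm}$ by the rule that $g_{0}$ is the identity and $g_{k}=g_{j}r_{s}$ if $j,k$ are joined by an edge of colour $s$. The triangles with numbers $0,1,2,3$ form a triangle with side $20$, and one of the remaining triangles is attached to each of its sides, as in a pinwheel. The union is a simple polygon. Two triangles have a common side only if their numbers are adjacent in the tree.

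\begin{definition}
Let $\tau\subset\Pi$ be a domain. Its window $\omega_{s}$ is the set of the points of $F_{s}$ near which $\tau$ coincides with $\Pi$. Put
\begin{equation}
\Omega_{\pm}=\bigcup_{j}g_{j}\tau\ \cup\bigcup_{(s,j):\ s_{\pm}j\neq j}g_{j}\omega_{s}. \label{om}
\end{equation}
We call $\tau$ a tile if both sets $\Omega_{\pm}$ are domains.
\end{definition}

\begin{lemma}
\label{l1}For any tile $\tau$, the domains $\Omega_{+}$ and $\Omega_{-}$ are isospectral.
\end{lemma}

\textbf{Proof.} To a function $u$ on $\Omega_{\pm}$ we assign the vector function $U=(u\circ g_{0},\dots ,u\circ g_{6})$ on $\tau$. This identification preserves the $L^{2}$ norm and the Dirichlet integral. Let $P_{s}^{\pm}$ be the permutation matrix of $s_{\pm}$, and let $J=\mathrm{diag}(1,-1,-1,-1,1,1,1)$. The space $H^{1}(\Omega_{\pm})$ consists of those $U\in H^{1}(\tau)^{7}$ for which
\begin{equation}
(I-P_{s}^{\pm})U=0\ \text{ on }\omega_{s},\qquad s=a,b,c. \label{N}
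\end{equation}
The entries of $J$ have opposite signs at the two ends of each edge. Hence the $j$-th component of $(I+JP_{s}^{\pm}J)U$ equals $U_{j}-U_{k}$ if $k=s_{\pm}j\neq j$, and it equals $2U_{j}$ if $s_{\pm}j=j$. So $H_{0}^{1}(\Omega_{\pm})$ is given by the conditions
\begin{equation}
(I+JP_{s}^{\pm}J)U=0\ \text{ on }\omega_{s},\qquad U=0\ \text{ on }\partial\tau\setminus(\omega_{a}\cup\omega_{b}\cup\omega_{c}). \label{D}
\end{equation}

Consider the sets
\begin{gather*}
L_{0}=\{1,2,3\},\quad L_{1}=\{0,2,6\},\quad L_{2}=\{0,3,4\},\quad L_{3}=\{0,1,5\},\\
L_{4}=\{3,5,6\},\quad L_{5}=\{1,4,6\},\quad L_{6}=\{2,4,5\}.
\end{gather*}
It follows from (\ref{perm}) that $s_{+}(L_{k})=L_{s_{-}k}$ for all $s$ and $k$. Thus the matrix $A$ defined by $(AU)_{k}=\sum_{j\in L_{k}}U_{j}$ satisfies $AP_{s}^{+}=P_{s}^{-}A$. Any two of the sets $L_{k}$ have exactly one common point. Therefore $AA^{T}$ is the sum of $2I$ and the matrix of ones, and $A$ is invertible. Since the matrices $P_{s}^{\pm}$ are symmetric, $A^{T}A$ commutes with each $P_{s}^{+}$. Hence the orthogonal matrix $T=A(A^{T}A)^{-1/2}$ satisfies $TP_{s}^{+}=P_{s}^{-}T$.

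Multiplication by $T$ maps the space (\ref{N}) for $Y_{+}$ onto the space (\ref{N}) for $Y_{-}$. Multiplication by $JTJ$ does the same for (\ref{D}). Both maps preserve the $L^{2}$ norm and the Dirichlet integral, so the corresponding Laplacians are unitarily equivalent. \hfill$\Box$

\section{Domains of different homotopy types.}

Let $d=p+q+1$, where $p,q\geq 1$. We use polar coordinates $(\rho ,\varphi)$ in $\triangle$ centred at the common vertex of $a$ and $b$, with $\varphi =0$ on $a$ and $\varphi =\pi /3$ on $b$. The remaining coordinates in $\Pi$ are $(z',z'')\in\mathbb{R}^{p}\times\mathbb{R}^{q-1}$, where $z''$ is absent if $q=1$. Put
\[
w=\big((\rho -2)^{2}+|z'|^{2}\big)^{1/2}.
\]
Let $\tau$ be the prism $\Pi$ from which the following two sets are removed:
\begin{equation}
\Big\{w\leq\frac{1}{5}\Big\},\qquad \Big\{\frac{2}{5}\leq w\leq\frac{3}{5},\ \ \varphi\leq\frac{\pi}{12},\ \ |z''|\leq\frac{1}{2}\Big\}. \label{cut}
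\end{equation}
For $d=3$ the first set is a tunnel from $F_{a}$ to $F_{b}$. The second one is a circular groove in $F_{a}$ around the entrance to the tunnel. When two copies of $F_{a}$ are glued, the two grooves form a closed ring-shaped cavity.

The boundaries of $\tau$ and of $\Omega_{\pm}$ consist of finitely many smooth pieces which meet transversally, and all three sets are Lipschitz domains. In particular, $\tau$ is a tile. Below, $\simeq$ denotes homotopy equivalence and $\vee$ denotes the wedge sum.

\begin{theorem}
\label{t1}For any $p,q\geq 1$, the Lipschitz domains $\Omega_{\pm}\subset\mathbb{R}^{p+q+1}$ are isospectral, and
\begin{align}
\Omega_{+}&\simeq (S^{p}\times S^{q})\vee(S^{p}\times S^{q})\vee S^{p}, \label{hp}\\
\Omega_{-}&\simeq \big(S^{p}\times(S^{q}\vee S^{q})\big)\vee S^{p}\vee S^{p}. \label{hm}
\end{align}
Their rational cohomology rings are not isomorphic. In particular, $\Omega_{+}$ and $\Omega_{-}$ are not homotopy equivalent and not homeomorphic.
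\end{theorem}

\textbf{Remarks.} 1) For $d=3$ the fundamental groups are
\[
\pi_{1}(\Omega_{+})=\mathbb{Z}^{2}*\mathbb{Z}^{2}*\mathbb{Z},\qquad \pi_{1}(\Omega_{-})=\big(\mathbb{Z}\times(\mathbb{Z}*\mathbb{Z})\big)*\mathbb{Z}*\mathbb{Z}.
\]
They are not isomorphic, since both spaces are aspherical and are not homotopy equivalent.

2) For $d\geq 5$ one can take $p,q\geq 2$, and then both domains are simply connected.

\textbf{Proof.} The domains are isospectral by Lemma \ref{l1}. We transfer the functions $\rho ,w,z',z''$ to $\Omega_{\pm}$ by means of the maps $g_{j}$. They are continuous there.

The part $\{\rho >3\}$ of $\Omega_{\pm}$ is not affected by the removal of the sets (\ref{cut}). It is the product of a cube and a simply connected planar region, so it is contractible. The part $\{\rho <4\}$ does not meet the copies of $F_{c}$. Its components correspond to the components of the tree with the edges of colour $c$ deleted. These are
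\begin{equation}
\begin{array}{llll}
Y_{+}: & 2\overset{b}{-}0\overset{a}{-}1\overset{b}{-}4,\qquad & 3\overset{a}{-}6,\qquad & 5;\\[3pt]
Y_{-}: & 1\overset{a}{-}0\overset{b}{-}2\overset{a}{-}5, & 3\overset{b}{-}6, & 4.
\end{array} \label{ch}
\end{equation}

Consider a chain from (\ref{ch}) with $m$ vertices and $\nu$ edges of colour $a$. The corresponding component $C$ of $\{\rho <4\}$ is a sector with a polar angle $\psi\in(0,m\pi /3)$, multiplied by a cube, from which the copies of the sets (\ref{cut}) are removed. By a radial deformation in the variables $(\rho -2,z')\in\mathbb{R}^{p+1}$, the set $C$ retracts onto its part $\{w\leq 4/5\}$. This part is a product $S^{p}\times B$. Here $B$ is obtained from the $(q+1)$-dimensional box
\[
\{(w,\psi ,z'')\}=(1/5,\,4/5]\times(0,\,m\pi /3)\times(-1,1)^{q-1}
\]
by removing disjoint convex cells. Each edge of colour $a$ gives a closed cell in the interior of the box. Each unglued copy of $F_{a}$ gives a notch at an end of the box, which does not affect the homotopy type. Thus $B$ is homotopy equivalent to a wedge of $\nu$ spheres $S^{q}$.

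The set $C\cap\{\rho >3\}$ is contractible. Consequently, $\Omega_{\pm}$ is homotopy equivalent to the wedge of the three components $C$. By (\ref{ch}), the values of $\nu$ are $1,1,0$ for $Y_{+}$ and $2,0,0$ for $Y_{-}$. This gives (\ref{hp}) and (\ref{hm}).

For a connected space $Z$, let $\sigma(Z)$ be the dimension of the space of those classes in $H^{*}(Z;\mathbb{Q})$ whose product with every class of positive degree is zero. This number depends only on the cohomology ring. It equals $1$ for a sphere. It is additive under wedge sums of spaces with nontrivial reduced cohomology, and it is multiplicative under products by the K\"{u}nneth formula. Hence
\[
\sigma(\Omega_{+})=1+1+1=3,\qquad \sigma(\Omega_{-})=2+1+1=4,
\]
and the rings are not isomorphic. \hfill$\Box$

\medskip
\textbf{Example.} Take $d=3$ and any $N\geq 1$. The eigenvalues of a product are the sums of the eigenvalues of its factors. Therefore the $N+1$ Lipschitz domains $\Omega_{+}^{j}\times\Omega_{-}^{N-j}\subset\mathbb{R}^{3N}$, $0\leq j\leq N$, are mutually isospectral. No two of them are homotopy equivalent, since the values $\sigma =3^{j}4^{N-j}$ are all different.

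\section{A contractible tile.}

From now on $d\geq 6$ and $n=d-1\geq 5$. Homology is taken with integer coefficients, and a space is called acyclic if it has the homology of a point. Besides standard facts on handles, general position and PL balls (see \cite{RS}), we need two theorems.

(A) (Kervaire \cite{Ke}.) A closed PL manifold which has the homology of $S^{n}$, $n\geq 5$, bounds a compact contractible PL manifold.

(B) (Smale \cite{Sm}; see \cite{RS} for the PL version.) Let $d\geq 6$. A closed PL manifold homotopy equivalent to $S^{d}$ is a PL sphere. A compact contractible $d$-dimensional PL manifold with simply connected boundary is a PL ball.

We fix a finite acyclic two-dimensional complex $K$ with a nontrivial fundamental group $\Gamma$. For example, one can take the complex of the presentation
\[
\Gamma =\langle x,y\mid x^{3}=y^{5}=(xy)^{2}\rangle
\]
of the binary icosahedral group, which has order $120$. The group $\Gamma$ is perfect, and $H_{2}(\Gamma)=0$ because $H_{2}(\Gamma)$ is a quotient of $H_{2}(K)$ by Hopf's theorem. Let
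\[
G=\Gamma_{0}\times\Gamma_{1}\times\dots\times\Gamma_{6}
\]
be the product of seven copies of $\Gamma$, which we regard as numbered by the vertices of $Y_{-}$. By the K\"{u}nneth formula,
\begin{equation}
H_{1}(G)=H_{2}(G)=0. \label{sp}
\end{equation}

Each involution $s_{-}$ has five orbits, namely two pairs and three fixed points. For an orbit $e$, let $\delta_{e}:\Gamma\rightarrow G$ be the homomorphism which puts its argument in the positions $k\in e$ and the unit element in the other positions. Let $\Lambda_{s}$ be the free product of five copies of $\Gamma$, one for each orbit of $s_{-}$. We denote by
\[
\iota_{s}:\Lambda_{s}\rightarrow G
\]
the homomorphism which equals $\delta_{e}$ on the factor corresponding to $e$.

We construct the windows first. Embed $K$ in $S^{n}$, which is possible since $n\geq 5$. Let $X$ be a smooth regular neighbourhood of $K$, and let $X'$ be the closure of its complement. The manifold $X$ is acyclic, and so is $X'$ by Alexander duality. Since $K$ has codimension at least $3$, general position gives
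\[
\pi_{1}(\partial X)\cong\pi_{1}(X)=\Gamma ,\qquad \pi_{1}(X')=1.
\]
Thus the same boundary can be filled in two ways. One filling keeps its fundamental group, and the other kills it.

Fix an $(n-1)$-disc in $\partial X=\partial X'$. Take an $n$-ball and attach five copies of $X$ to it along this disc, one for each orbit of $s_{-}$. We denote the resulting boundary connected sum by $N_{s}$. Let $M_{s}$ be obtained in the same way, but with $X'$ in place of $X$ for the two orbits which are pairs. Both manifolds are acyclic, and $\partial M_{s}=\partial N_{s}$. By van Kampen's theorem,
\[
\pi_{1}(\partial M_{s})=\pi_{1}(N_{s})=\Lambda_{s},
\]
and $M_{s}$ has the following property:

\medskip
$(*)$ \textit{The map $\Lambda_{s}\rightarrow\pi_{1}(M_{s})$ is onto. Its kernel is the normal closure of the two factors which correspond to the pairs.}
\medskip

Both $M_{s}$ and $N_{s}$ embed in $S^{n}$. Indeed, each of $X$ and $X'$ lies in an $n$-ball and meets the boundary of this ball exactly along the chosen disc. If we attach these balls instead of $X$ and $X'$, we obtain a larger ball, which contains the manifold in question.

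\begin{lemma}
\label{l2}There exists a compact connected $n$-dimensional manifold $\Sigma_{0}$ with the boundary $\partial N_{a}\sqcup\partial N_{b}\sqcup\partial N_{c}$ such that

1) $\pi_{1}(\Sigma_{0})=G$, and the inclusion of $\partial N_{s}$ induces $\iota_{s}$ for a suitable choice of base paths,

2) the closed manifold $\Sigma_{0}\cup N_{a}\cup N_{b}\cup N_{c}$ has the homology of $S^{n}$.
\end{lemma}

\textbf{Proof.} We start with the disjoint union of the smooth manifolds $N_{s}\times[0,1]$ and attach handles of indices $1,2,3$, always away from the bottoms $N_{s}\times\{0\}$. The closure of the rest of the boundary will be called the upper boundary. The initial manifold deformation retracts onto its upper boundary. Turning the handles upside down, we see that the following holds at each stage. If the handles attached so far have indices at most $i$, then the manifold is obtained from its upper boundary, up to homotopy, by attaching cells of dimensions at least $n+1-i$.

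First we connect the three pieces by two $1$-handles. The result is a spin manifold, since each $N_{s}$ embeds in $S^{n}$. Its fundamental group is $\Lambda_{a}*\Lambda_{b}*\Lambda_{c}$, and the maps $\iota_{s}$ define a homomorphism of this group to $G$. This homomorphism is onto. Indeed, each of the vertices $1,\dots ,6$ is fixed by some $s_{-}$, so the image contains $\Gamma_{1},\dots ,\Gamma_{6}$. It also contains $\delta_{\{0,1\}}(\Gamma)$, and hence $\Gamma_{0}$.

Since $G$ is finitely presented, the kernel is the normal closure of finitely many elements. We represent them by disjoint embedded circles in the upper boundary. Then we attach $2$-handles along these circles, with the framings for which the spin structure extends. We get a spin manifold $V_{1}$ with $\pi_{1}(V_{1})=G$. It has the homotopy type of a finite two-dimensional complex. Thus $H_{2}(V_{1})$ is a free abelian group of finite rank, and the other reduced homology groups vanish by (\ref{sp}).

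Since $H_{2}(G)=0$, Hopf's theorem shows that $\pi_{2}(V_{1})\rightarrow H_{2}(V_{1})$ is onto. The manifold $V_{1}$ is obtained from its upper boundary by attaching cells of dimensions at least $n-1\geq 4$. Hence a basis of $H_{2}(V_{1})$ can be represented by maps of $S^{2}$ into the upper boundary. As $n\geq 5$, we may assume that these maps are disjoint embeddings. Their normal bundles have rank $n-2\geq 3$ and zero second Stiefel--Whitney class, so they are trivial. Attaching $3$-handles along these spheres, we get an acyclic manifold $V$ with $\pi_{1}(V)=G$.

Let $\Sigma_{0}$ be the upper boundary of $V$. The manifold $V$ is obtained from $\Sigma_{0}$ by attaching cells of dimensions at least $n-2\geq 3$. Therefore $\Sigma_{0}$ is connected and $\pi_{1}(\Sigma_{0})\cong\pi_{1}(V)$. The inclusion of $\partial N_{s}$ in $V$ passes through $N_{s}$, and so it induces $\iota_{s}$. This proves 1). The manifold in 2) is the boundary of the acyclic manifold $V$, and it has the homology of a sphere by Poincar\'{e}--Lefschetz duality. \hfill$\Box$

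\medskip
We now triangulate all these manifolds compatibly and regard them as PL manifolds. The next lemma places them in the prism $\Pi$ in such a way that the windows are flat.

\begin{lemma}
\label{l3}There exists a compact contractible $d$-dimensional PL submanifold $W\subset\overline{\Pi}$ such that
\[
\partial W=\Sigma_{0}\cup M_{a}\cup M_{b}\cup M_{c},\qquad W\cap\partial\Pi =M_{a}\sqcup M_{b}\sqcup M_{c},\qquad M_{s}\subset F_{s}.
\]
\end{lemma}

\textbf{Proof.} Embed $M_{s}$ in $S^{n}$, and let $M_{s}'$ be the closure of the complement. It is acyclic by Alexander duality. Consider the closed manifolds
\[
\Sigma =\Sigma_{0}\cup M_{a}\cup M_{b}\cup M_{c},\qquad \Sigma'=\Sigma_{0}\cup M_{a}'\cup M_{b}'\cup M_{c}'.
\]
Collapsing an acyclic subcomplex to a point does not change homology. If we collapse the three fillings in $\Sigma$, in $\Sigma'$, or in the manifold from Lemma \ref{l2}, we get the same space. Hence $\Sigma$ and $\Sigma'$ have the homology of $S^{n}$. By (A), they bound compact contractible PL manifolds $W$ and $W'$.

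Glue $W$ and $W'$ along $\Sigma_{0}$. The boundary of the result consists of the three spheres $M_{s}\cup M_{s}'$. We fill these spheres with balls $B_{s}$ and obtain a closed PL manifold $S$. The set $W''=W'\cup B_{a}\cup B_{b}\cup B_{c}$ is a union of contractible pieces glued along the acyclic sets $M_{s}'$. It is simply connected and acyclic, and therefore contractible. Thus $S=W\cup W''$ is the union of two contractible manifolds which meet along the homology sphere $\Sigma$. It follows that $S$ is simply connected and has the homology of $S^{d}$. By (B), it is a PL sphere.

Choose a small $n$-simplex in the interior of each $M_{s}'$, and let $D_{s}$ be the closure of its complement in $\partial B_{s}$. Then $D_{s}$ is an $n$-ball which contains $M_{s}$ in its interior. We connect $B_{a}$ with $B_{b}$, and $B_{b}$ with $B_{c}$, by two disjoint thin tubes. The tubes run in the interior of $W'$ and end inside the chosen simplices. The union of the three balls and the two tubes is a PL ball in $S$. Hence the closure $Q$ of its complement is also a PL ball. By construction,
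\[
W\subset Q,\qquad W\cap\partial Q=M_{a}\sqcup M_{b}\sqcup M_{c},
\]
and the balls $D_{s}$ are disjoint and lie in $\partial Q$.

By the disc theorem, there is a PL homeomorphism $\partial Q\rightarrow\partial\Pi$ which takes each $D_{s}$ into $F_{s}$. It extends conically to a PL homeomorphism $Q\rightarrow\overline{\Pi}$. The image of $W$ has the required properties. \hfill$\Box$

\section{A topological ball and its isospectral partner.}

Let $\tau$ be the interior of the manifold $W$ from Lemma \ref{l3}. Its windows are the interiors of the manifolds $M_{s}$. Since $W$ meets $\partial\Pi$ only inside the open faces $F_{s}$, two copies $g_{j}W$ and $g_{k}W$ intersect only if $j,k$ are adjacent in the tree. In this case they meet along the common copy of $M_{s}$. Therefore
\[
W_{\pm}=\bigcup_{j}g_{j}^{\pm}W
\]
are compact PL manifolds, and their interiors are the sets $\Omega_{\pm}$ given by (\ref{om}). So $\tau$ is a tile.

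\begin{theorem}
\label{t2}For any $d\geq 6$, the polyhedra $\Omega_{\pm}\subset\mathbb{R}^{d}$ are isospectral and contractible, and

1) the closure of $\Omega_{+}$ is PL homeomorphic to a closed ball,

2) the group $\pi_{1}(\partial\Omega_{-})$ maps onto $\Gamma$, and $\Omega_{-}$ is not homeomorphic to an open ball.
\end{theorem}

\textbf{Remarks.} 1) The domains in this theorem are homotopy equivalent, unlike those in Theorem \ref{t1}. They are distinguished by their boundaries.

2) Here $\Gamma$ can be the fundamental group of any finite acyclic two-dimensional complex, provided that it is nontrivial.

\textbf{Proof.} Isospectrality follows from Lemma \ref{l1}. The manifold $W_{\pm}$ is built along a tree from contractible pieces which are glued along acyclic sets. It is contractible by the van Kampen and Mayer--Vietoris theorems, and so is its interior.

The boundary $\partial W_{\pm}$ consists of seven copies $\Sigma_{0}^{j}=g_{j}\Sigma_{0}$ and nine fillings. If $k=s_{\pm}j\neq j$, then $\Sigma_{0}^{j}$ and $\Sigma_{0}^{k}$ are glued along $\partial M_{s}$ by the identity map. If $s_{\pm}j=j$, then the boundary component $\partial M_{s}$ of $\Sigma_{0}^{j}$ is filled with $M_{s}$. The graph of this decomposition is a tree. Hence, by van Kampen's theorem and $(*)$, the group $\pi_{1}(\partial W_{\pm})$ is the quotient of the free product of seven copies of $G$ by the following relations.

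\medskip
(R1) If $k=s_{\pm}j\neq j$, then $\delta_{e}(h)$ in the $j$-th copy equals $\delta_{e}(h)$ in the $k$-th copy for all orbits $e$ of $s_{-}$ and all $h\in\Gamma$.

(R2) If $s_{\pm}j=j$, then $\delta_{e}(h)=1$ in the $j$-th copy for both two-point orbits $e$ of $s_{-}$ and all $h\in\Gamma$.
\medskip

Note that the orbits $e$ refer to $Y_{-}$ in both cases, since the tile is the same.

Let us prove 2). We map the $j$-th copy of $G$ to $\Gamma$ by the projection $\mathrm{pr}_{j}$ on the factor $\Gamma_{j}$. The composition $\mathrm{pr}_{j}\circ\delta_{e}$ is the identity if $j\in e$, and it is trivial otherwise. If $k=s_{-}j$, then $j$ and $k$ lie in the same orbit of $s_{-}$, so (R1) holds. If $s_{-}j=j$, then $j$ lies in neither of the two-point orbits, so (R2) holds. We obtain an epimorphism $\pi_{1}(\partial W_{-})\rightarrow\Gamma$.

Suppose that $\Omega_{-}$ is homeomorphic to $\mathbb{R}^{d}$. Then a collar $\partial W_{-}\times(0,1)$ in $\Omega_{-}$ contains the complement of a large closed ball of $\mathbb{R}^{d}$. This complement is simply connected, and it contains a thinner collar. But the inclusion of the thinner collar in the first one induces an isomorphism of their nontrivial fundamental groups. This is a contradiction.

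Let us prove 1). Let $f_{j}:G\rightarrow\pi_{1}(\partial W_{+})$ be the homomorphism of the $j$-th copy, and put
\[
E_{j}=\{k:\ f_{j}(\Gamma_{k})\neq 1\}.
\]
We need to show that all the sets $E_{j}$ are empty. First,
\begin{equation}
f_{j}\circ\delta_{e}\ \text{ is trivial if and only if }\ e\cap E_{j}=\varnothing . \label{or}
\end{equation}
The ``if'' part is clear. Conversely, let $f_{j}\circ\delta_{e}$ be trivial and $k\in e$. The commutator of $\delta_{e}(h)$ with an element $h'\in\Gamma_{k}$ is the element $[h,h']\in\Gamma_{k}$, and it lies in the kernel of $f_{j}$. Since $\Gamma$ is perfect, the whole group $\Gamma_{k}$ lies in this kernel.

We apply (\ref{or}) to the orbit $e=\{k,s_{-}k\}$ of an element $k\in E_{j}$. Relations (R1) and (R2) give, respectively,
\begin{align}
E_{j}&\subset E_{i}\cup s_{-}(E_{i})&&\text{if }s_{+}j=i\neq j, \label{r1}\\
E_{j}&\subset\mathrm{Fix}(s_{-})&&\text{if }s_{+}j=j. \label{r2}
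\end{align}
By (\ref{perm}), the sets of fixed points are
\[
\mathrm{Fix}(a_{-})=\{3,4,6\},\quad \mathrm{Fix}(b_{-})=\{1,4,5\},\quad \mathrm{Fix}(c_{-})=\{2,5,6\}.
\]

Now we move to the centre of $Y_{+}$ along two of its arms. The vertex $4$ is fixed by $a_{+}$ and $c_{+}$, so $E_{4}\subset\{6\}$ by (\ref{r2}). Since $b_{+}1=4$, rule (\ref{r1}) gives $E_{1}\subset\{3,6\}$. Since $c_{+}1=1$, rule (\ref{r2}) improves this to $E_{1}\subset\{6\}$. Finally, $a_{+}0=1$ and $a_{-}6=6$, and thus
\[
E_{0}\subset\{6\}.
\]
The vertex $5$ is fixed by $a_{+}$ and $b_{+}$, so $E_{5}\subset\{4\}$. Since $c_{+}2=5$, we have $E_{2}\subset\{1,4\}$. Since $a_{+}2=2$, we have $E_{2}\subset\{4\}$. Finally, $b_{+}0=2$ and $b_{-}4=4$, and thus
\[
E_{0}\subset\{4\}.
\]
Hence $E_{0}$ is empty. The tree is connected, so all the sets $E_{j}$ are empty by (\ref{r1}). This means that $\partial W_{+}$ is simply connected. By (B), the contractible manifold $W_{+}$ is a PL ball. \hfill$\Box$

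\section{Limits of the construction.}

The two domains in each of our pairs have the same homology groups. This cannot be avoided by another choice of the tile, as the following simple analogue of a formula of Davis \cite{D2} shows.

\begin{lemma}
For any tile $\tau$ and any $i$,
\[
H_{i}(\Omega_{+})\cong H_{i}(\Omega_{-})\cong H_{i}(\tau)\oplus\bigoplus_{s=a,b,c}H_{i}(\tau\cup\omega_{s},\omega_{s})^{2}.
\]
\end{lemma}

\textbf{Proof.} The windows have collars, so adding an unglued window to a tile does not change its homotopy type. Starting from the centre, we attach the copies of $\tau$ one at a time. A new copy, attached along $\omega_{s}$, retracts onto its neighbour by the reflection in their common face. Hence the exact sequence of the pair splits, and by excision this step adds the summand $H_{i}(\tau\cup\omega_{s},\omega_{s})$. Each of the trees has two edges of every colour. \hfill$\Box$

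\medskip
Thus we do not decide whether the Betti numbers of a Euclidean domain can be heard. Our domains have edges, and the questions of section 1 are not settled here for domains with smooth boundaries. We also leave open the first question for non-smooth planar domains and the second question for $d\leq 5$.

\end{document}
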